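\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[all]{xy}

\newcommand{\bQ}{\mathbb Q}\newcommand{\bZ}{\mathbb Z}\newcommand{\bF}{\mathbb F}
\newcommand{\bC}{\mathbb C}\newcommand{\bA}{\mathbb A}\newcommand{\bD}{\mathbb D}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}\newcommand{\fB}{\mathfrak B}
\newcommand{\sS}{\mathsf S}\newcommand{\sM}{\mathsf M}\newcommand{\sW}{\mathsf W}
\newcommand{\Ga}{\Gamma}\newcommand{\La}{\Lambda}
\newcommand{\ov}{\overline}\newcommand{\wt}{\widetilde}
\newcommand{\one}{\mathbf 1}\newcommand{\iHom}{\underline{\mathrm{Hom}}}
\newcommand{\Sh}{\mathrm{Sh}}\newcommand{\Igs}{\mathrm{Igs}}
\newcommand{\Gr}{\mathrm{Gr}}\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Bun}{\mathrm{Bun}}\newcommand{\Div}{\mathrm{Div}}
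\newcommand{\IH}{\mathrm{IH}}\newcommand{\IC}{\mathrm{IC}}\newcommand{\RH}{\mathrm{RH}}
\DeclareMathOperator{\Spd}{Spd}\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}

\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}\newtheorem*{lem*}{Lemma}
\newtheorem*{prop*}{Proposition}\newtheorem*{cor*}{Corollary}
\newtheorem*{conj*}{Conjecture}
\newtheorem*{thmA}{Theorem A}\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}\newtheorem*{rems*}{Remarks}

\title[The local plectic conjecture for intersection cohomology]{The local plectic conjecture for intersection cohomology, at all pairs of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the restriction of Nekov\'a\v r--Scholl's plectic conjecture to every decomposition group, for the $\ell$-adic intersection cohomology of all minimally compactified Shimura varieties of abelian type. There is no condition on the level or on ramification, and $\ell$ may equal the residue characteristic $p$. We also prove an integral version for the cohomology of the open Shimura variety.
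\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $(G,X)$ be a Shimura datum with $G=\mathrm R_{F/\bQ}H$ for a totally real field $F$, let $[\mu]$ be its class of cocharacters, and let $E$ be its reflex field. The \emph{plectic Galois group} $\Aut_F(F\otimes_\bQ\ov\bQ)$ permutes the classes of cocharacters of $G_{\ov\bQ}$, and the stabilizer $\Ga^{[\mu]}_{F/\bQ}$ of $[\mu]$ contains $\Ga_E$. Nekov\'a\v r--Scholl \cite[Conjecture 6.1]{NS16} expect this stabilizer to act on the cohomology of the Shimura variety $\Sh_K=\Sh_K(G,X)$. Li-Huerta \cite{LH22} states their expectation as follows, in terms of the minimal compactification $\ov\Sh_K$.

\begin{conj*}
The object $\IH(\ov\Sh_{K,\ov\bQ},\ov\bQ_\ell)$ of $D^b(\Ga_E,\ov\bQ_\ell)$ has a canonical lift to $D^b(\Ga^{[\mu]}_{F/\bQ},\ov\bQ_\ell)$.
\end{conj*}

An embedding $\ov\bQ\to\ov\bQ_p$ determines a place $v$ of $E$ and a \emph{plectic decomposition group} $\Ga^{[\mu]}_{F_p/\bQ_p}\supseteq\Ga_{E_v}$, namely the stabilizer of $[\mu]$ in $\Aut_{F\otimes\bQ_p}(F\otimes_\bQ\ov\bQ_p)$. The \emph{local} plectic conjecture asks for a lift from $\Ga_{E_v}$ to this group.

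For $\ell\ne p$, Li-Huerta obtains such a lift for the basic locus of an abelian type Shimura variety at hyperspecial level with $p\neq2$, and for Shimura varieties uniformized by Drinfeld spaces at maximal level \cite[Theorems A and B]{LH22}. Daniels--van Hoften--Kim--Zhang \cite[\S1.4]{DHKZ26} obtain a Weil group version for the torsion cohomology of open Shimura varieties of abelian type, when $p$ splits completely in $F$ and $\ell$ is prime to $p\cdot\#\pi_0(Z_G)$. They report that Feng--Tamiozzo--Zhang are studying general $p$. Caraiani--Hamann--Zhang \cite{CHZ26} express intersection cohomology through Hecke operators on $\Bun_G$, for $\ell\ne p$ and unramified PEL data of types A and C. For $\ell=p$, Jiang--Pan \cite{JP26} use partial Sen operators to construct a global plectic action on certain localizations of the locally analytic completed cohomology of Hilbert modular varieties.

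We prove the local conjecture for all Shimura data of abelian type.

\begin{thmA}
Assume that $(G,X)$ is of abelian type. Let $p$ and $\ell$ be any primes, possibly equal, and let $K\subseteq G(\bA_f)$ be any compact open subgroup. Then the object $\IH(\ov\Sh_{K,\ov\bQ_p},\bQ_\ell)$ of $D^b(\Ga_{E_v},\bQ_\ell)$ has a canonical lift to $D^b(\Ga^{[\mu]}_{F_p/\bQ_p},\bQ_\ell)$. These lifts are compatible with the action of $G(\bA_f)$ on the tower.
\end{thmA}

For the open Shimura variety the result is integral.

\begin{thmB}
In the situation of Theorem A, let $K=K_pK^p$ with $K^p$ neat and $K_p$ arbitrary. Then the object $R\Ga(\Sh_{K,\ov\bQ_p},\bZ_\ell)$ of $D^b(\Ga_{E_v},\bZ_\ell)$ has a canonical lift to $D^b(\Ga^{[\mu]}_{F_p/\bQ_p},\bZ_\ell)$. These lifts are compatible with the action of $G(\bA_f)$, and the resulting action on cohomology groups respects cup products.
\end{thmB}

\begin{rems*}\hfill
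\begin{enumerate}[(1)]
\item Take $\ell=p$ in Theorem B, reduce modulo $p^m$, and shrink $K_p$. This gives commuting actions of $\Ga^{[\mu]}_{F_p/\bQ_p}$ and $G(\bQ_p)$ on integral completed cohomology, in all degrees and without localizing.
\item We only use that $G_{\bQ_p}$ is a Weil restriction from a finite \'etale $\bQ_p$-algebra. The abelian type hypothesis enters only through the two results quoted in \ref{ss:inputs}.
\item We do not prove the global conjecture. The actions at different primes are constructed separately, and we establish no relations between them. We also do not compare our action with that of \cite{JP26}.
\end{enumerate}
\end{rems*}

We now describe the proofs. As in \cite{LH22} and \cite{Tam19}, we want a family over a base with $[F:\bQ]$ legs whose restriction to the diagonal is the given space. As in \cite{DHKZ26}, the Igusa stack supplies such a family. We construct a compactified version
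\begin{equation}\label{eq:plectic}
\begin{split}
\xymatrix{\cY_K^\delta\ar[r]\ar[d]&\cY_K\ar[d]^-f\\
\Div^1_{E_v}\times\Spd\bC_p^\flat\ar[r]^-\delta&\fB,}
\end{split}\tag{$\Box$}
\end{equation}
where $\cY^\delta_K$ is a stacky form of $\ov\Sh_K$, and $\fB$ is a $K(\pi,1)$ for the plectic decomposition group. Three difficulties remain.

First, we must show that direct images under $f$ are locally constant. For $\ell=p$ this cannot be done by way of local Shimura varieties, since already the open disc has infinite-dimensional mod $p$ cohomology. We instead join $\cY_K$ to $\ov\Sh_K$ by a correspondence that is smooth in Mann's six functor formalism \cite{Man22}, and transport local acyclicity across it. This requires a criterion for local acyclicity at the boundary, where the stabilizers are $p$-adic Lie groups of positive dimension.

Second, permutations of the legs must act on complexes. The geometric Satake equivalence of \cite{FS21}, which is used for this in \cite{LH22}, assumes $\ell\neq p$. We prove the part of fusion that we need by a dimension count.

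Third, the truncations defining $\IC$ take place on $\ov\Sh_K$ and not on its stacky form, so our correspondence does not transport them. We transport the untruncated boundary complexes, which form a cube, and truncate only after taking cohomology. The truncation is performed by Looijenga's local Hecke operators \cite{Loo88} at an auxiliary prime, and these commute with the plectic group. The cube is modeled on weighted cohomology \cite{GHM94} and on Morel's formula for intermediate extensions \cite{Mor08}.

\subsection*{Outline}
Section \ref{s:coeff} contains the sheaf theory, including the criterion at the boundary. Section \ref{s:base} studies $\fB$, and \S\ref{s:satake} treats fusion. We construct the diagram \eqref{eq:plectic} in \S\ref{s:family}, prove Theorem B in \S\ref{s:plectic}, and prove Theorem A in \S\ref{s:IH}.

\subsection*{Notation}
All v-stacks are small and live on perfectoid spaces over $\bF_p$, with absolute Frobenius $\phi$. Put $C=\bC_p^\flat$, so that $\Spd C=\Spd\bC_p$. Topological groups are viewed as v-sheaves, derived categories are $\infty$-categories, and functors are derived. For a profinite group $\Ga$ and $\La\in\{\bZ_\ell,\bQ_\ell\}$, let $D(\Ga,\La)$ be the derived category of condensed $\La$-modules with $\Ga$-action. The subcategory $D^b(\Ga,\La)$ consists of the objects whose underlying complex is perfect.

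\section{Sheaves on towers}\label{s:coeff}
We first set up a formalism that treats $\ell\ne p$ and $\ell=p$ together. We then apply it to ramified towers of projective varieties, and deduce a Riemann extension theorem. In this section, stacks and their products are over $\Spd C$.

\subsection{}\label{ss:six}
Let $D^{\mathrm{oc}}(Y)$ be the category of overconvergent objects of $D_{\text{\'et}}(Y,\bZ)$, and define $D^{\mathrm{oc}}(Y,\bF_\ell)$ likewise. On these categories, $g_*$ means the right adjoint of $g^*$. It commutes with restriction of scalars and with finite \'etale base change. Fix a pseudouniformizer $\varpi$ of $C$, and put
\[
\cD(Y)=\begin{cases}D_{\text{\'et}}(Y,\bF_\ell)&\text{if }\ell\ne p,\\ D^a_\blacksquare(\cO_Y^+/\varpi)^\varphi&\text{if }\ell=p.\end{cases}
\]
The second category is Mann's category of solid almost $\varphi$-modules. Write $\one$ for the unit. By a \emph{flag bundle} or an \emph{affine bundle} we mean a map which, over every strictly totally disconnected space, is a flag variety or an affine space over a given untilt of characteristic $0$.

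We use the following results. For $\ell\neq p$ see \cite{Sch17,FS21}, for $\ell=p$ see \cite[\S\S3.6--3.10]{Man22} and \cite{HaM22}, and for the extension to stacks see also \cite[\S3.4]{HeM24}.
\begin{enumerate}[a)]
\item $\cD$ satisfies v-descent and is a six functor formalism. For $\ell=p$, the six functors commute with forgetting $\varphi$.
\item We have $g_!=g_*$ if $g$ is proper and quasi-pro-\'etale, a map of projective $\bC_p$-varieties, a flag bundle, or the map $[\Spd C/\Pi]\to\Spd C$ for a torsion-free pro-$p$ $p$-adic Lie group $\Pi$. We call composites of base changes of these maps \emph{cohomologically proper}.
\item Separated \'etale maps, smooth maps of $\bC_p$-varieties, flag bundles and affine bundles are cohomologically smooth. In relative dimension $r$ we have $g^!\one=\one(r)[2r]$, and for affine bundles also $g_!\one=\one(-r)[-2r]$. From now on \emph{smooth} means cohomologically smooth. Smooth pullback commutes with all pushforwards.
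\item There is a fully faithful symmetric monoidal functor $\RH:D^{\mathrm{oc}}(Y,\bF_\ell)\to\cD(Y)$ commuting with pullbacks and colimits. Every dualizable object of $\cD(Y)$ comes from a locally constant complex with perfect stalks. For $\ell\ne p$ the functor is the inclusion. For $\ell=p$ it is $-\otimes\cO_Y^{+a}/\varpi$ \cite[Theorem 3.9.23]{Man22}.
\end{enumerate}
Call an object of $\cD(Y)$ \emph{overconvergent} if it lies in the image of $\RH$. This condition is v-local and stable under colimits. By adjunction,
\begin{equation}\label{eq:RH}
g_*\RH(A)=\RH(g_*A)\quad\text{whenever $g_*\RH(A)$ is overconvergent.}
\end{equation}

\subsection{}\label{ss:suave}
Let $g:Y\to S$ admit $!$-functors, and put $\bD A=\iHom(A,g^!\one)$. An object $A$ of $\cD(Y)$ is \emph{suave} over $S$ if the natural map
\[
\theta_{A,N}:\mathrm{pr}_1^*\bD A\otimes\mathrm{pr}_2^*N\to\iHom(\mathrm{pr}_1^*A,\mathrm{pr}_2^!N)
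\]
on $Y\times_SS'$ is invertible for all $S'\to S$ and all $N\in\cD(S')$. This is the abstract form of universal local acyclicity, and it has the following formal properties \cite[\S\S4.4--4.5]{HeM24}.

Suave objects form a thick subcategory, on which $\bD$ is an involution commuting with base change. They are preserved by base change, by smooth pullback and by cohomologically proper pushforward. Indeed, \'etale pullback and cohomologically proper pushforward carry $\theta_{A,N}$ to the map $\theta$ for the image of $A$. Suaveness can be checked after pullback along a smooth surjection. Finally, $\one$ is suave if $g$ is smooth, and suave means dualizable if $g$ is the identity.

\subsection{}\label{ss:excision}
A \emph{stratification} will mean a finite filtration by open substacks that are stable under specialization.
\begin{lem*}\hfill
\begin{enumerate}[a)]
\item If $g_n:Y_n\to Y$ is a cofiltered system of proper quasi-pro-\'etale maps with limit $g$, then $\varinjlim g_{n*}\one=g_*\one$.
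\item Let $j$ be an open immersion with image stable under specialization, and let $i$ be its complement. Then $j_!\one=\RH(j_!\bF_\ell)$ and $i_*\one=\RH(i_*\bF_\ell)$. Hence $j_!j^*\to\mathrm{id}\to i_*i^*$ is a fiber sequence, and overconvergence can be checked on the strata of a stratification.
\end{enumerate}
\end{lem*}
\begin{proof}
By base change we may assume that the target $Y$ is strictly totally disconnected. Then so are the $Y_n$. Part a) follows because $\cO^+/\varpi$ and locally constant functions both turn limits of affinoid perfectoid spaces into colimits.

In b), the open subset is pulled back from $\pi_0(Y)$. It is therefore a filtered union of open and closed subsets, for which the two formulas are clear. Pass to the colimit, using a). The fiber sequence follows from the projection formula. So do the identities $j_!\RH(A)=\RH(j_!A)$ and $i_*\RH(A)=\RH(i_*A)$, which give the last assertion.
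\end{proof}

\subsection{}\label{ss:projective}
For a projective $\bC_p$-variety $Z$, let $\cD_c(Z)\subseteq\cD(Z)$ be the thick subcategory generated by the $g_*\one$, for all maps $g:Z'\to Z$ of projective varieties.
\begin{lem*}
The objects of $\cD_c(Z)$ are suave over $\Spd C$ and overconvergent. The category $\cD_c(Z)$ is stable under $\bD$, and under $j_!j^*$ for Zariski open immersions $j$.
\end{lem*}
\begin{proof}
Stability under $j_!j^*$ follows from base change and Lemma \ref{ss:excision}.b). By resolution of singularities, the same lemma, and induction on dimension, the $g_*\one$ with $Z'$ smooth and connected already generate. These are suave and self-dual up to shift. Such a $g$ is smooth over a dense Zariski open subset of $Z$, where $g_*\one$ is dualizable and hence overconvergent. The restriction of $g_*\one$ to the complement again lies in $\cD_c$, so noetherian induction finishes the proof.
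\end{proof}

\subsection{}\label{ss:tower}
Let $\Pi$ be a torsion-free pro-$p$ $p$-adic Lie group, and let $\Pi=\Pi_0\supseteq\Pi_1\supseteq\dotsb$ be open normal subgroups with trivial intersection. Let $Z_0\leftarrow Z_1\leftarrow\dotsb$ be finite maps of normal projective $\bC_p$-varieties, with compatible actions of $\Pi/\Pi_n$ on $Z_n$. Let $U\subseteq Z_0$ be a Zariski open subset whose preimage in each $Z_n$ is dense and is a $\Pi/\Pi_n$-torsor over $U$. Put
\[
Z=\varprojlim Z_n^\diamondsuit,\qquad\cZ=[Z/\Pi],
\]
and write $j$ for $U\to\cZ$ and for its analogs on the $Z_n$.

A \emph{boundary functor} $\partial$ is a composite, possibly empty, of functors $i_*i^*$ for Zariski locally closed immersions $i$ into $Z_0$. Taking preimages, we let $\partial$ act on any stack over $Z_0$.
\begin{prop*}
The object $\partial j_*\one$ of $\cD(\cZ)$ is suave over $\Spd C$ and overconvergent, and its formation commutes with every base change $S\to\Spd C$. Moreover, $R\Ga(\cZ,\partial j_*\bF_\ell)$ equals $R\Ga(Z_0,\partial j_*\bF_\ell)$, computed on the scheme $Z_0$.
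\end{prop*}
The proof tests suaveness at each finite level, much as admissibility is tested in \cite[Theorem V.7.1]{FS21}.
\begin{proof}
Let $\Psi_n$ be pullback along the finite \'etale map $[Z/\Pi_n]\to\cZ$, followed by pushforward along $[Z/\Pi_n]\to Z_n$. The latter map is cohomologically proper, because $[Z/\Pi_n]\to[Z_n/\Pi_n]$ is proper and quasi-pro-\'etale. We claim that, for any $S$ and any $A\in\cD(\cZ\times S)$,
\begin{equation}\label{eq:colim}
A|_{Z\times S}=\varinjlim\nolimits_n\Psi_n(A)|_{Z\times S}.
\end{equation}
We omit $S$ from the notation. The maps
\[
g_n:Z\times_{Z_n}[Z/\Pi_n]\to Z\times_{Z_0}\cZ
\]
are proper and quasi-pro-\'etale, and their limit is the graph $g$ of $Z\to\cZ$. By base change and the projection formula, the $n$-th term of \eqref{eq:colim} is $\mathrm{pr}_{1!}(g_{n*}\one\otimes\mathrm{pr}_2^*A)$. By Lemma \ref{ss:excision}.a), the colimit is $\mathrm{pr}_{1!}(g_*\one\otimes\mathrm{pr}_2^*A)=A|_Z$. This proves the claim. In particular, the $\Psi_n$ are jointly conservative on $\cZ\times S$.

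Let $\cD_c(\cZ)$ consist of the $A$ with $\Psi_n(A)\in\cD_c(Z_n)$ for all $n$. Such an $A$ is overconvergent by \eqref{eq:colim}. It is suave, because each $\Psi_n(\theta_{A,N})=\theta_{\Psi_n(A),N}$ is invertible. Let $u$ be a Zariski open immersion into $Z_0$. The $\Psi_n$ commute with $\bD$ and $u_!u^*$, so $\cD_c(\cZ)$ is stable under both. The formula $u_*u^*=\bD u_!u^*\bD$ on suave objects now shows that $u_*u^*$ preserves $\cD_c(\cZ)$ and commutes there with base change. Together with Lemma \ref{ss:excision}.b), this gives the same two properties for $\partial$.

The same argument shows that boundary functors preserve $\cD_c(Z_n)$. Thus $\Psi_n(j_*\one)=j_*j^*\one$ lies in $\cD_c(Z_n)$, so $j_*\one$ lies in $\cD_c(\cZ)$. This proves the first assertion.

Finally, $\Psi_0(\partial j_*\one)=\partial j_*\one$. The last assertion follows from \eqref{eq:RH} and the comparison between algebraic and analytic direct images \cite[3.7.2, 3.8.1]{Hub96}, which allows $\ell=p$ because $\bC_p$ has characteristic $0$.
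\end{proof}

\subsection{}\label{ss:riemann}
We deduce a variant of Scholze's Hebbarkeitssatz \cite[\S2.3]{Sch15}. Write $(-)_*$ for almost elements.
\begin{cor*}
Let $V\to\cZ\times S$ be smooth, and let $V^\circ$ be the preimage of $U$. For every pseudouniformizer $\varpi$ of $C$, restriction
\[
H^0(V,(\cO^+/\varpi)_*)\to H^0(V^\circ,(\cO^+/\varpi)_*)
\]
is bijective. In particular, $V^\circ$ is dense in $V$.
\end{cor*}
\begin{proof}
Take $\ell=p$. Since $Z_n$ is normal, the cone of $\bF_p\to j_*\bF_p$ on $Z_n$ lies in degrees $\geq1$. The transition maps in \eqref{eq:colim} for $A=j_*\one$ preserve the unit section. So the cone of $\one\to j_*\one$ on $\cZ$ is $\RH(N)$ with $N$ in degrees $\geq1$. By Proposition \ref{ss:tower} and smooth base change, the same is true on $V$. Now forget $\varphi$ and take global sections. On a strictly totally disconnected space, $\RH(N)$ lies in degrees $\geq1$, since every module over a ring of locally constant $\bF_p$-valued functions is flat. By descent its global sections on $V$ do too, which gives bijectivity. For density, apply this to an open substack disjoint from $V^\circ$.
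\end{proof}

\section{The plectic base}\label{s:base}
In this section we define the base $\fB$ of our family. We then check that its universal cover is acyclic, also for $p$-torsion coefficients.

\subsection{}\label{ss:base}
Put $\Sigma=\Hom(F,\ov\bQ_p)$ and $\Ga=\Ga^{[\mu]}_{F_p/\bQ_p}$. The decomposition $G_{\ov\bQ_p}=\prod_{\tau\in\Sigma}H_\tau$ gives $\mu=\sum_\tau\mu_\tau$. Here $\mu_\tau$ is a minuscule, possibly central, class of cocharacters of $G_{\ov\bQ_p}$ supported on $H_\tau$. Since $F\otimes\ov\bQ_p=\ov\bQ_p^\Sigma$, an element of $\Ga$ is a tuple $\gamma=(\gamma_\tau)$ in $\Ga_{\bQ_p}^\Sigma$ such that
\[
\tau\mapsto\gamma_\tau\tau\text{ is a permutation of }\Sigma,\qquad\gamma_\tau\mu_\tau=\mu_{\gamma_\tau\tau}.
\]
The constant tuples form $\Ga_{E_v}$. Choose a finite Galois extension $L/\bQ_p$ splitting $F$ and $G$. Then $\Ga_L^\Sigma$ is open and normal in $\Ga$. Let $\Delta$ be the quotient.

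For a closed subfield $k$ of $\bC_p$, put $\Div^1_k=\Spd k/\phi^\bZ$. Define
\[
\wt B=(\Div^1_{\bC_p})^\Sigma\times\Spd C,\qquad B=(\Div^1_L)^\Sigma\times\Spd C.
\]
These are spatial diamonds by \cite[Proposition II.1.21]{FS21}. Let $\Ga$ act on $\wt B$ by $(\gamma x)_{\gamma_\tau\tau}=\gamma_\tau x_\tau$, and trivially on the last factor. Put
\[
\fB=[\wt B/\Ga]=[B/\Delta].
\]
The diagonal induces $\delta:\Div^1_{E_v}\times\Spd C\to\fB$. The identification $\Spd C=\Spd\bC_p$ gives a point $b:\Spd C\to\wt B$ on the diagonal.

\subsection{}\label{ss:drinfeld}
The assertion about covers below is Drinfeld's lemma \cite[\S16.3]{SW20}. We include a proof of its cohomological complement.
\begin{prop*}
The diamond $\wt B$ is connected, all its finite \'etale covers split, and $H^i(\wt B,\bF_\ell)=0$ for $i>0$. Hence $R\Ga(\wt B,A)=A_b$ for every bounded complex $A$ whose cohomology sheaves are locally constant with finite $\ell$-primary stalks. The same holds for $\Div^1_{\bC_p}\times\Spd C$.
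\end{prop*}
\begin{proof}
Remove the factors $\Div^1_{\bC_p}$ one at a time. The projections are qcqs, so the stalks of their \'etale direct images, including the nonabelian $R^1$, are computed on geometric fibers. It therefore suffices to treat $Y=\Div^1_{\bC_p}\times\Spa(C',C'^+)$ with $C'$ algebraically closed. By \cite[Lemma 16.3.2]{SW20}, $Y$ is connected and simply connected. It remains to treat $H^i$ for $i\geq2$.

Write $\bC_p^\flat$ as the completed union of local fields $k\cong\bF_{p^f}(\!(t)\!)$. Then $Y$ is the limit of the spaces $(\Spd k/\phi^\bZ)\times\Spa(C',C'^+)=D^*/\sigma^\bZ$. Here $D^*$ is the perfectoid punctured open unit disc over $C'$, and $\sigma$ is the $C'$-linear map with $\sigma(t)=t^{p^f}$.

If $\ell\ne p$, then $D^*$ has cohomology only in degrees $0$ and $1$, and the latter dies after adjoining $t^{1/\ell}$ to $k$. So in the limit only the group cohomology of $\sigma^\bZ$ remains, and it vanishes in degrees $\geq2$.

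Let $\ell=p$. We have $H^i(D^*,\cO)=0$ for $i>0$. By the Artin--Schreier sequence, it suffices to show that $h\mapsto h^p-h$ is surjective on $\cO(D^*)/(\sigma-1)$. An element of $\cO(D^*)$ is a series $g=\sum_{i\in\bZ[1/p]}a_it^i$ with $|a_i|r^i\to0$ for all $0<r<1$. Split it as $g_++g_-$ according to whether $i>0$ or $i\leq0$. Then $g_+=(1-\sigma)\sum_{n\geq0}\sigma^ng_+$. For $i\leq0$, solve $b_i^{p^f}-b_i=a_i$. For all but finitely many such $i$ we have $|a_i|<1$, and then we take $|b_i|=|a_i|$. The series $h=\sum_{i\leq0}b_it^i$ converges, and $h^{p^f}=\sigma(h+g_-)$. So $g\equiv h^{p^f}-h$, which is the image of $h+h^p+\dots+h^{p^{f-1}}$.
\end{proof}

\section{Symmetrized Satake sheaves}\label{s:satake}
The convolution Grassmannian is smooth, but it depends on an ordering of the legs. Here we show that the direct image of its constant sheaf does not. The method, extension across the diagonals, is that of \cite[\S VI.9]{FS21}. A dimension count of the kind found in \cite{NP01,Hai06} takes the place of perverse sheaves.

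\subsection{}\label{ss:Gr}
A point of $B$ gives legs $x_\tau$ on the Fargues--Fontaine curve for $\bQ_p$, each with an $L$-structure on its untilt. A modification of type $\lambda$ at $x$ is the same as one of type $\gamma\lambda$ at $\gamma x$, for $\gamma\in\Gal(L/\bQ_p)$. We normalize types so that, for $\mathbb G_m$, type $1$ turns $\cO$ into $\cO(1)$.

Let $\Gr\to B$ be the Beilinson--Drinfeld Schubert variety of modifications of the trivial $G$-bundle bounded by $\mu_\tau$ at $x_\tau$, where the bounds add when legs meet \cite[Lecture 20]{SW20}. For an ordering $o$ of $\Sigma$, let $\Gr_o\to B$ parametrize chains of modifications of the trivial bundle, of type $\mu_\tau$ at $x_\tau$, performed in the order $o$. This is an iterated flag bundle of dimension $n=\langle2\rho,\mu\rangle$.

Convolution $c_o:\Gr_o\to\Gr$ is surjective. It is cohomologically proper, as one sees by factoring it through its graph. The group $G'=G(\bQ_p)/Z_G(\bQ_p)$ acts on these spaces. The group $\Delta$ acts on $\Gr$ over $\Bun_G$, and it permutes the $\Gr_o$.

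Stratify $B$ according to which of the equations $x_{\tau'}=\gamma x_\tau$ hold, for $\tau\ne\tau'$ and $\gamma\in\Gal(L/\bQ_p)$. Let $B^\circ$ be the open locus where none of those with $\gamma\tau=\tau'$ holds, and let $\Gr^\circ$ be its preimage. Then $B^\circ$ is $\Delta$-stable and contains the diagonal. Over $B^\circ$, legs that meet modify different factors of $G_L$. So $c_o$ is bijective on geometric points over $\Gr^\circ$, and hence is an isomorphism there \cite[Lemma 12.5]{Sch17}.

\subsection{}\label{ss:cells}
Consider the affine Grassmannian at a single leg in $\Div^1_L$. Choose a split maximal torus and a Borel subgroup of $G_L$. For a cocharacter $\nu$, let $O_\nu$ be the Iwahori orbit of the corresponding lattice $t^\nu$, and put $|\nu|=\max_{w}\langle w\rho,\nu\rangle$, where $w$ runs over the Weyl group. The $O_\nu$ are the preimages of Bruhat cells under the projections from Schubert cells to flag varieties \cite[\S VI.2]{FS21}, so they stratify every Schubert variety. Note that $O_0$ is a point.
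\begin{lem*}
Let $\lambda$ be minuscule. The space of pairs in $O_\nu\times O_{\nu'}$ whose second member is a modification of type $\lambda$ of the first is either empty or an affine bundle over $O_\nu$ of dimension at most $|\lambda|+|\nu'|-|\nu|$.
\end{lem*}
\begin{proof}
The modifications of $t^\nu$ of type $\lambda$ form a flag variety. The stabilizer of $t^\nu$ in the Iwahori group acts on it through a Borel subgroup, which is opposite to a positive system $\Phi_\nu$ making $\nu$ dominant. Each Borel orbit contains exactly one point $t^{\nu+\lambda'}$ with $\lambda'$ conjugate to $\lambda$, and these points lie in different Iwahori orbits. So the fiber over $t^\nu$, if nonempty, is the Bruhat cell with $\lambda'=\nu'-\nu$. By equivariance we get a bundle of such cells. Let $\rho_\nu$ be the half sum of $\Phi_\nu$. The dimension of the cell is
\[
\#\{\alpha\in\Phi_\nu:\langle\alpha,\lambda'\rangle=1\}=|\lambda|+\langle\rho_\nu,\nu'-\nu\rangle\leq|\lambda|+|\nu'|-|\nu|.\qedhere
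\]
\end{proof}

\subsection{}\label{ss:hom}
\begin{prop*}
The object $c_{o*}\one$ is overconvergent. For any orderings $o$ and $o'$, the fiber of the restriction map
\[
\RHom_{\Gr}(c_{o*}\one,c_{o'*}\one)\to\RHom_{\Gr^\circ}(\one,\one)
\]
lies in degrees $\geq2$. This remains true after base change to any perfectoid space over $\Spd C$.
\end{prop*}
\begin{proof}
Over a stratum of $B$, Beauville--Laszlo gluing identifies a chain of bundles with a chain of lattices at each of the distinct legs. Stratify further by the Iwahori orbits of all the lattices. Reading chains backwards, Lemma \ref{ss:cells} shows that each stratum of $\Gr_o$ is an iterated affine bundle over a stratum of $\Gr$. So on each stratum of $\Gr$, the object $c_{o*}\one$ is an iterated extension of objects $\one(-r)[-2r]$. It is therefore overconvergent by Lemma \ref{ss:excision}.b).

By base change, the source of the restriction map is $\RHom(\kappa_!\one,\one)$ for the projection $\kappa:\Gr_o\times_\Gr\Gr_{o'}\to\Gr_{o'}$. The source of $\kappa$ parametrizes chains that begin and end at the trivial bundle, with one step of type $\mu_\tau$ and one of type $-\mu_\tau$ for each $\tau$. Stratify it as above. The bounds in Lemma \ref{ss:cells} telescope, so each stratum $V$ is smooth of some dimension $r\leq2\sum_\tau|\mu_\tau|=n$ over a stratum of $B$. By Lemma \ref{ss:excision}.b), the fiber in question is an iterated extension of the complexes $\RHom(\one,(\kappa|_V)^!\one)$, for the $V$ lying over $B\smallsetminus B^\circ$.

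Fix such a $V$. Its stratum in $B$ is open in the image of a section $s$ of a projection $B=B'\times(\Div^1_L)^k\to B'$, with $k\geq1$. Let $s_V:V\to V\times(\Div^1_L)^k$ be the base change of $s$ along $V\to B'$. The maps $V\to B'$ and $\Gr_{o'}\to B$ are smooth of dimensions $r$ and $n$. Therefore
\[
(\kappa|_V)^!\one=s_V^!\RH(\mathbb L)[2r-2n]
\]
for a rank one local system $\mathbb L$ pulled back from $V$. By Lemma \ref{ss:excision}.b) and full faithfulness, $\RHom(\one,s_V^!\RH(\mathbb L))$ is the \'etale cohomology of $\mathbb L$ with supports in the image of $s_V$.

To see that this lies in degrees $\geq2$, it suffices to know that locally constant functions with finitely many values extend uniquely across the image of $s_V$, on every \'etale open. That statement does not involve $\ell$, so we may check it with $\bF_{\ell'}$-coefficients for a prime $\ell'\neq p$. Then $\Div^1_L$ is $\ell'$-cohomologically smooth of dimension $1$ \cite[Proposition II.1.21]{FS21}. So $s_V^!\bF_{\ell'}$ lies in degree $2k\geq2$, as required. The whole argument applies unchanged after base change.
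\end{proof}

\subsection{}\label{ss:fusion}
\begin{cor*}
There is a functor $\La\mapsto\cA(\La)$ from finite abelian $\ell$-groups to $D^{\mathrm{oc}}([\Gr/G'\times\Delta])$ which restricts to the constant sheaf functor over $\Gr^\circ$, and whose pullback to $[\Gr/G']$ is $\La\mapsto c_{o*}\La$ for each $o$. It is unique up to a contractible choice.
\end{cor*}
\begin{proof}
By \eqref{eq:RH} and d\'evissage, $c_{o*}\La$ commutes with base change. Apply Proposition \ref{ss:hom} to the terms $\Gr\times G'^k$ of the \v Cech nerve. We obtain the same bound on $[\Gr/G']$ for $\bF_\ell$-linear maps $c_{o*}\bF_\ell\to c_{o'*}\bF_\ell$. It persists for $\bZ$-linear maps, since $A\otimes_\bZ\bF_\ell=A\oplus A[1]$ for an $\bF_\ell$-complex $A$. By d\'evissage it then holds for maps $c_{o*}\La\to c_{o'*}\La'$.

So restriction to $[\Gr^\circ/G']$ is an equivalence from the full subcategory spanned by all the $c_{o*}\La$ to the full subcategory spanned by the constant sheaves $\La$. This equivalence is $\Delta$-equivariant. Transport the tautological $\Delta$-equivariant structure on constant sheaves through it.
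\end{proof}

\section{Compactified plectic Shimura varieties}\label{s:family}
We now construct the diagram \eqref{eq:plectic}. The main step is to descend the minimal compactification, with its boundary strata, to $\Bun_G$. The idea of recovering it from functions on the open part is due to Zhang \cite{Zha23}, who treats PEL data.

\subsection{}\label{ss:inputs}
Let $(G,X)$ be of abelian type, and let $K^p$ be neat. Let $Z^\circ_{K^p}\subseteq Z_{K^p}$ be the limits over $K_p$ of the diamonds of $\Sh_{K_pK^p,\bC_p}\subseteq\ov\Sh_{K_pK^p,\bC_p}$. Let $\Fl\to\Spd\bC_p$ be the flag variety of modifications of type $\mu$ of the trivial bundle. We choose the sign of $\mu$ so that $\Fl$ is the target of the Hodge--Tate period map $\pi_{\mathrm{HT}}$; this does not affect $\Ga$.

The group $G(\bQ_p)\times\Ga_{E_v}\times\phi^\bZ$ acts on $\Fl$ over $\Bun_G$. The image of $\Fl$ is the open substack $\Bun_{G,\mu}$ of bundles whose first Chern class is that of $\mu$ and whose Harder--Narasimhan point is at most the Galois average of $\mu$. Every such bundle is attained over every untilt \cite[\S3.5]{CS17}, \cite{Rap18}. We use the following two theorems.
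\begin{enumerate}[a)]
\item (\cite[\S1.2]{DHKZ26}, with \cite[Definition 5.4]{Kim25}.) There is a tower of v-stacks $\Igs_{K^p}\to\Bun_{G,\mu}$ with an action of $G(\bA_f^p)$, and there are equivariant isomorphisms $Z^\circ_{K^p}\cong\Igs_{K^p}\times_{\Bun_G}\Fl$ over $\Fl$. Under them, $G(\bQ_p)\times\Ga_{E_v}\times\phi^\bZ$ acts through the second factor.
\item (\cite[Theorem 1.5]{HJ23} and \cite[\S4.4]{BP21}, extending \cite{Sch15}.) The map $\pi_{\mathrm{HT}}$ extends equivariantly to $Z_{K^p}$, and $\Fl$ is covered by quasicompact open subsets whose preimages in $Z_{K^p}$ are affinoid perfectoid.
\end{enumerate}

For $K=K_pK^p$, intersect $K$ with the closure of $Z_G(\bQ)$ in $G(\bA_f)$, and let $J\subseteq K_p$ be the projection of this intersection. Then $\Pi=K_p/J$ acts on $Z_{K^p}$, and $Z^\circ_{K^p}$ is a $\Pi$-torsor over $\Sh_{K,\bC_p}$. Put $\cZ_K=[Z_{K^p}/\Pi]$.

Call $K_p$ \emph{small} if $\Pi$ is torsion-free and pro-$p$. Then we are in the situation of \ref{ss:tower}. Shrinking $K_p$ replaces $\Pi$ by the image of the smaller group, so for fixed $K^p$ the small $K_p$ are cofinal.

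\subsection{}\label{ss:corr}
Let $Q\to S$ be one of the maps
\[
\Fl\times\Spd C\to\Spd\bC_p\times\Spd C,\qquad\Gr_o\to B,\qquad\Gr\to B.
\]
Put $R_Q=\Fl\times_{\Bun_G\times\Spd C}Q$, where the first factor maps to $\Spd C=\Spd\bC_p$ by its structure map. A point of $R_Q$ is a bundle with two meromorphic trivializations. So $K_p\times K_p$ acts on $R_Q$, and it acts through its quotient $\Xi$ by the diagonal copy of $J$.
\begin{lem*}
In the diagram
\[
[\Fl/\Pi]\times_{\Spd C}S\longleftarrow[R_Q/\Xi]\longrightarrow[Q/\Pi],
\]
the right arrow is smooth and surjective. The left arrow is smooth in the first two cases.
\end{lem*}
\begin{proof}
Both projections $\Xi\to\Pi$ have kernel $K_p$. A $\Pi$-torsor over a strictly totally disconnected space is trivial. So over any such space, the right and left arrows are base changes of $[\Fl/K_p]\to\Bun_G\times\Spd C$ and $[Q/K_p]\to\Bun_G\times S$, respectively. For $Q\neq\Gr$, each of these is the composite of a base change of $[*/K_p]\to\Bun_G$ with an iterated flag bundle. The map $[*/K_p]\to\Bun_G$ is separated and \'etale \cite[Theorem III.2.4]{FS21}, which gives smoothness.

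For surjectivity, we show that the last bundle $\cE$ of a chain in $\Gr_o$ lies in $\Bun_{G,\mu}$. First Chern classes add under modifications, so $\cE$ has the correct one. Let $\chi$ be a Galois invariant dominant weight, and let $V$ be a representation of $G_{\bQ_p}$ that is geometrically isotypic of highest weight $\chi$. A modification of type $\mu_\tau$ raises the largest slope of the vector bundle attached to $V$ by at most $\langle\chi,\mu_\tau\rangle$. Hence the Harder--Narasimhan point $\nu$ of $\cE$ satisfies $\langle\chi,\nu\rangle\leq\langle\chi,\mu\rangle$ for all such $\chi$. This is the required inequality.
\end{proof}

\subsection{}\label{ss:Igsbar}
\begin{prop*}
There is a tower of v-stacks $\ov\Igs_{K^p}\to\Bun_{G,\mu}$, containing $\Igs_{K^p}$ as an open substack, for which \ref{ss:inputs}.a) holds with $Z_{K^p}$ in place of $Z_{K^p}^\circ$.
\end{prop*}
\begin{proof}
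Let $R=\Fl\times_{\Bun_G}\Fl$, with projections $s$ and $t$. This is $R_Q$ in the first case of \ref{ss:corr}. Put $W=Z_{K^p}\times_{\Fl,s}R$, with open part $W^\circ$. The descent datum defining $\Igs_{K^p}$ is a map $\alpha:W^\circ\to Z_{K^p}^\circ$ over $t$. It is invariant under the first copy of $G(\bQ_p)$ and equivariant for the second. We will extend it to $W\to Z_{K^p}$.

Take $K_p$ small. By Lemma \ref{ss:corr}, Corollary \ref{ss:riemann} applies to $[W/\Xi]$ and to everything separated and \'etale over it. In particular $W^\circ$ is dense in $W$, since $W\to[W/\Xi]$ is open. As $Z_{K^p}$ is separated, extensions of $\alpha$ are unique, and we may construct them locally. So replace $W$ by its part over an affinoid open of $\Spd\bC_p\times\Spd C$ and over $t^{-1}(U)$, where $U\subseteq\Fl$ is quasicompact with affinoid perfectoid preimage. Let $\Spa(A,A^+)$ be the tilt of this preimage.

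Let $g\in A^+$ and $m\geq1$. By continuity, the class of $\alpha^*g$ in $\cO^+/\varpi^m$ is invariant under an open subgroup $\Xi'$ of $\Xi$ preserving $W$. It therefore descends to $[W^\circ/\Xi']$. By Corollary \ref{ss:riemann}, it extends uniquely to a section of $(\cO^+/\varpi^m)_*$ on $[W/\Xi']$. These extensions are compatible with shrinking $\Xi'$, with changing $m$, and with sums and products. In the limit we get a continuous ring map $A^+\to\cO^\circ(W)$ extending $\alpha^*$. It is linear over the copy of $\cO_C$ coming from $t$. So each map $\Spa(A',A'^+)\to W$ gives a map $\Spa(A',A'^\circ)\to\Spa(A,A^+)$. Since $Z_{K^p}$ is proper, this extends uniquely to a map $\Spa(A',A'^+)\to Z_{K^p}$. Thus $\alpha$ extends.

By density, the extension lies over $t$. It satisfies the cocycle condition, because the open part is also dense in the pullback of $Z_{K^p}$ to $\Fl\times_{\Bun_G}R$, by the same argument. So $Z_{K^p}$ descends along the v-cover $\Fl\to\Bun_{G,\mu}$. The compatibilities with the group actions and with $K^p$ are equalities between maps to separated v-sheaves. They hold on dense open subsets, and hence everywhere.
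\end{proof}

\subsection{}\label{ss:strata}
Recall that $\ov\Sh_K(\bC)=G(\bQ)\backslash(X^*\times G(\bA_f)/K)$, where $X^*$ is the union of $X$ and its rational boundary components. Fix a minimal parabolic subgroup of $G$. Let $G=P_0,P_1,\dots,P_r$ be the standard parabolics attached to these components, with unipotent radicals $N_a$. Let $\sS_a\subseteq\ov\Sh_K$ be the stratum of type $P_a$. We number them so that each $\bigcup_{a'\geq a}\sS_{a'}$ is closed.

A point of $\sS_a$ has the form $[x,g]$, with $x$ in a component attached to $P_a$. Fix a prime $q\neq p$. Let $\sS_a^0\subseteq\sS_a$ be the open and closed subset where one can take $g_q\in P_a(\bQ_q)$.
\begin{lem*}
The subsets $\sS_a$ and $\sS_a^0$ are defined over $E$. Their preimages in $Z_{K^p}$ descend to locally closed substacks of $\ov\Igs_{K^p}$.
\end{lem*}
\begin{proof}
Every complex point of $\varprojlim_K\ov\Sh_K$ has the form $[x,g]$, with $x$ in a component attached to some $P_a$. We claim that the Zariski closure of its stabilizer in $G(\bQ_q)$ has unipotent radical $g_q^{-1}N_ag_q$.

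We may take $g=1$. The stabilizer in $G(\bA_f)$ is then the closure of $G(\bQ)_x$. It contains $N_a(\bA_f)$, because $N_a(\bQ)$ is dense there. Let $G_x\subseteq P_a$ be the Zariski closure of $G(\bQ)_x$. Up to finite index, $G_x/N_a$ is an extension of a group with compact real points by the normal subgroup of $P_a/N_a$ acting trivially on the boundary component. So $G_x/N_a$ is reductive. The stabilizer in $G(\bQ_q)$ is normalized by $G(\bQ)_x$. Its Zariski closure is therefore a normal subgroup of $G_{x,\bQ_q}$ containing $N_a$, and the claim follows.

The parabolic $P_a$ is the normalizer of $N_a$, and distinct standard parabolics are not conjugate. So at infinite level, the stabilizer of a point determines both $a$ and the coset $P_a(\bQ_q)g_q$. This applies to all geometric points, since their residue fields over $E$ embed into $\bC$. The Galois action and the descent datum of Proposition \ref{ss:Igsbar} commute with $G(\bQ_q)$, so they preserve stabilizers. Taking images at level $K$ gives the lemma.
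\end{proof}

\subsection{}\label{ss:Y}
For $Q=\Gr$ or $\Gr_o$, put $Y_Q=\ov\Igs_{K^p}\times_{\Bun_G}Q$. This is a v-sheaf. By Proposition \ref{ss:Igsbar},
\[
W_Q:=Y_Q\times_QR_Q=Z_{K^p}\times_\Fl R_Q,
\]
equivariantly for $K_p\times K_p$. The diagonal copy of $J$ acts trivially on the right side. Since $W_Q\to Y_Q$ is surjective, $J$ acts trivially on $Y_Q$. We get Cartesian squares
\begin{equation}\label{eq:corr}
\begin{split}
\xymatrix{\cZ_K\times_{\Spd C}B\ar[d]_-{\pi_{\mathrm{HT}}}&[W_Q/\Xi]\ar[l]\ar[r]\ar[d]&[Y_Q/\Pi]\ar[d]^-\pi\\
[\Fl/\Pi]\times_{\Spd C}B&[R_Q/\Xi]\ar[l]\ar[r]&[Q/\Pi].}
\end{split}
\end{equation}

Define $\cY_K=[Y_\Gr/\Pi\times\Delta]$, with structure map $f:\cY_K\to\fB$. Over the diagonal of $\wt B$, the space $\Gr$ is $(\Fl/\phi^\bZ)\times\Spd C$. Hence the pullback of $\cY_K$ along $\delta$ is
\[
\cY^\delta_K=[Z_{K^p}/\Pi\times\Ga_{E_v}\times\phi^\bZ]\times\Spd C,
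\]
and the fiber of $\cY_K$ over $b$ is $\cZ_K$. This is the diagram \eqref{eq:plectic}.

By Lemma \ref{ss:strata}, all these stacks have substacks $\sS_a$ and $\sS_a^0$, and the two pullbacks of each to $[W_Q/\Xi]$ agree. Write $j$ for the inclusion of $\sS_0$, and write $\cA(\La)$ also for the pullback of the complex of Corollary \ref{ss:fusion} to $\sS_0\subseteq\cY_K$. The group $G(\bA_f)$ acts on the tower of the $\cY_K$ over $\fB$, compatibly with $\cA(\La)$.

\section{The plectic action}\label{s:plectic}
This section proves that our family has locally constant cohomology, including at the boundary. Theorem B follows. Throughout, $\La$ is a finite abelian $\ell$-group, and $\partial$ is a boundary functor built from the $\sS_a$ and $\sS_a^0$.

\subsection{}\label{ss:lisse}
\begin{thm*}
Let $K_p$ be small. Then $f_*\partial j_*\cA(\La)$ is bounded, with finite locally constant cohomology sheaves. Its formation commutes with every base change on $\fB$.
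\end{thm*}
\begin{proof}
We may pull back along the finite \'etale cover $B\to\fB$, where $\cA(\La)=c_{o*}\La$. By d\'evissage we may take $\La=\bF_\ell$. We first work in $\cD$. Let $\cN_Z$ and $\cN_Y$ denote $\partial j_*\one$ on $\cZ_K$ and on $[Y_{\Gr_o}/\Pi]$.

Take $Q=\Gr_o$ in \eqref{eq:corr}. By Lemma \ref{ss:corr}, all horizontal arrows are smooth, and those pointing right are surjective. By smooth base change and Proposition \ref{ss:tower}, the objects $\cN_Y$ and $\cN_Z$ have the same pullback to $[W_Q/\Xi]$. Hence $\pi_*\cN_Y$ and $\pi_{\mathrm{HT}*}\cN_Z$ have the same pullback to $[R_Q/\Xi]$.

The map $\pi_{\mathrm{HT}}$ is cohomologically proper, because $\cZ_K\to\ov\Sh_{K,\bC_p}\times_{\Spd C}[\Fl/\Pi]$ is proper and quasi-pro-\'etale. So $\pi_{\mathrm{HT}*}\cN_Z$ is suave over $\Spd C$ by Proposition \ref{ss:tower}. Its pullback to $[R_Q/\Xi]$ is then suave over $B$, and therefore $\pi_*\cN_Y$ is suave over $B$. Now $h:[\Gr_o/\Pi]\to B$ is cohomologically proper. We conclude that $h_*\pi_*\cN_Y$ is dualizable. The objects $\cN_Z$ and $\pi_{\mathrm{HT}*}\cN_Z$ commute with base change. By the identifications above, so do $\cN_Y$, $\pi_*\cN_Y$ and $h_*\pi_*\cN_Y$.

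It remains to return to \'etale sheaves. By proper base change, $\partial j_*(c_{o*}\one)=c_{o*}\cN_Y$ on $[Y_\Gr/\Pi]$. By the projection formula, the pullback of this object to the cover $[W_\Gr/\Xi]$ is the tensor product of the pullbacks of $\cN_Z$ and $c_{o*}\one$. So it is overconvergent, by Propositions \ref{ss:tower} and \ref{ss:hom}. This applies equally to each initial segment of the composite $\partial$, and after any base change. Repeated use of \eqref{eq:RH} gives $\RH(\partial j_*\cA(\bF_\ell))=c_{o*}\cN_Y$. Dualizable objects are overconvergent, so one more use of \eqref{eq:RH} gives
\[
\RH(f_*\partial j_*\cA(\bF_\ell))=h_*\pi_*\cN_Y.
\]
The theorem follows from \ref{ss:six}.d).
\end{proof}

\subsection{}\label{ss:lift}
The $\Ga$-torsor $\wt B\to\fB$ gives a morphism from $\cY_K$ to the site of finite continuous $\Ga$-sets. Let $\Phi_K(\partial,\La)$ be the direct image of $\partial j_*\cA(\La)$ under it. This is a complex of discrete $\Ga$-modules. Define a complex $\Phi^\delta_K(\partial,\La)$ of discrete $\Ga_{E_v}$-modules in the same way, from $\partial j_*\La$ on $\cY^\delta_K$. We have $\Ga_{E_v}$-equivariant maps
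\begin{equation}\label{eq:zigzag}
\Phi_K(\partial,\La)\longrightarrow\Phi_K^\delta(\partial,\La)\longleftarrow R\Ga(\ov\Sh_{K,\ov\bQ_p},\partial j_*\La).
\end{equation}
The first is restriction along $\delta$, using that $\cA(\La)=\La$ over $B^\circ$. The second is pullback along the morphism of sites which sends a scheme $U$ \'etale over $\ov\Sh_{K,E_v}$ to the pullback of $U^\diamondsuit/\phi^\bZ$ to $\cY_K^\delta$.
\begin{cor*}
Both maps in \eqref{eq:zigzag} are isomorphisms, for every $K_p$.
\end{cor*}
\begin{proof}
Let $K_p'$ be a small open normal subgroup of $K_p$. Each of the three complexes is the homotopy invariants of the corresponding bounded below complex at level $K_p'K^p$, under the finite Galois group of $\Sh_{K'_pK^p}\to\Sh_K$. So we may assume that $K_p$ is small.

Put $A=f_*\partial j_*\cA(\La)$. By Theorem \ref{ss:lisse}, the complexes underlying the first two terms are the cohomology of $A$ on $\wt B$ and on its diagonal. By Proposition \ref{ss:drinfeld}, both restrict isomorphically to $A_b=R\Ga(\cZ_K,\partial j_*\La)$. The resulting map from the third term to $A_b$ is an isomorphism, by Proposition \ref{ss:tower} and invariance of the cohomology of schemes under $\ov\bQ_p\subseteq\bC_p$.
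\end{proof}

Put $\Phi_K(\partial,\bZ_\ell)=\varprojlim_m\Phi_K(\partial,\bZ/\ell^m)$ in $D(\Ga,\bZ_\ell)$, and let $\Phi_K(\partial,\bQ_\ell)$ be obtained by inverting $\ell$. These objects lift $R\Ga(\ov\Sh_{K,\ov\bQ_p},\partial j_*\bZ_\ell)$ and its rational version. The diagram \eqref{eq:zigzag} is functorial for the units $\mathrm{id}\to i_*i^*$, and for Hecke translations that respect the subsets occurring in $\partial$.

\subsection{}
\begin{proof}[Proof of Theorem B]
The lift is $\Phi_K(\mathrm{id},\bZ_\ell)$. The stacks $\cY_K\to\fB$ and the complexes $\cA(\La)$ do not depend on $L$ or on an ordering, so it is canonical. It is compatible with $G(\bA_f)$ by \ref{ss:Y}.

For $\La=\bZ/\ell^m$, the action on cohomology is the monodromy of the cohomology sheaves of $f_*j_*\cA(\La)$. On $B$, these local systems have a product coming from the ring structure of $c_{o*}\La$, and it is the cup product at $b$. Over $B^\circ$ it comes from the ring $\La$, so it is $\Delta$-equivariant there. Since $B$ is connected, it is $\Delta$-equivariant everywhere.
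\end{proof}

\begin{rem*}
The separate factors of $\Ga$ can be seen on Chern classes. Fix a generator of $\bZ_\ell(1)$. Through $\pi_{\mathrm{HT}}$, the canonical bundle of the $\tau$-th factor of $\Fl$ gives a Kummer class $\eta_\tau\in H^2(\Sh_{K,\ov\bQ_p},\bZ_\ell)$. If $\tau$ comes first in $o$, this bundle extends equivariantly to $\Gr_o$, as a line bundle on the $\tau$-th untilt. So $\gamma\in\Ga_L^\Sigma$ multiplies $\eta_\tau$ by the inverse of the cyclotomic character of $\gamma_\tau$.
\end{rem*}

\section{Intersection cohomology}\label{s:IH}
We finish by expressing intersection cohomology in terms of the complexes lifted in \S\ref{s:plectic} and Hecke translations at $q$. This takes place entirely on the algebraic varieties $\ov\Sh_{K,E_v}$. Theorem A is then a formal consequence.

\subsection{}\label{ss:looijenga}
Let $K=K_pK^p$ with $K^p$ neat. Fix a maximal $\bQ$-split torus in our minimal parabolic. Call $q\ne p$ \emph{good} if $K=K^qK_q$ with $K_q=G(\bZ_q)$, for a reductive model over $\bZ_{(q)}$ to which this torus extends. All but finitely many primes are good. We take $q$ to be one of them.

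For $a\geq1$, the torus has a cocharacter $\lambda_a$ with values in $G^{\mathrm{der}}$ which is central in the standard Levi of $P_a$, and which acts with weights $e$ and $2e$ on the two graded pieces of the weight filtration of $\operatorname{Lie}N_a$. Here $e>0$ is an integer, which we may replace by any multiple. Let $z_a\in G(\bQ_q)$ be the $q$-component of $\lambda_a(q)\in G(\bQ)$. The $z_a$ commute with each other.

Take $e$ sufficiently divisible. Then the prime-to-$q$ component of $\lambda_a(q)$ lies in $gK^qg^{-1}$, for $g$ in a finite set of representatives of $P_a(\bA_f^q)\backslash G(\bA_f^q)/K^q$. Since $\lambda_a(q)$ fixes the boundary component pointwise and is central modulo $N_a$, it follows that $z_a$ fixes $\sS_a^0$ pointwise at infinite level at $q$.

Let $K'\subseteq K_q$ be a sufficiently small open subgroup containing $K_q\cap P_a$. Projection and translation by $z_a^{-1}$ give two maps $\ov\Sh_{K^qK'}\to\ov\Sh_K$ which agree on $\sS_a^0$. The first is \'etale along $\sS_a^0$ and identifies it with $\sS_a$. Let $i_a$ be the inclusion of $\sS_a$. For a Hecke equivariant complex $A$, we obtain endomorphisms of $i_a^*A$ and $i_a^!A$. These are the \emph{local Hecke operators}.

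Normalize $\IC$ to be $\bQ_\ell$ on $\sS_0$, and let $d_a$ be the codimension of $\sS_a$. We use the purity theorem behind Looijenga's proof of Zucker's conjecture.
\begin{thm*}[{\cite{Loo88}, \cite{LR91}; see also \cite[\S23]{GHM94}}]
The eigenvalues of the local Hecke operator have the form $q^{ew}$ with $w\in\bZ$. They satisfy $0\leq w<d_a$ on the cohomology sheaves of $i_a^*\IC$, and $w>d_a$ on those of $i_a^!\IC$.
\end{thm*}
The two bounds correspond under Verdier duality, and the case of non-simple $G^{\mathrm{ad}}$ follows from the simple case by the K\"unneth formula. Put
\[
\psi_a(t)=\prod_{0\leq w<d_a}(t-q^{ew}).
\]
Evaluated at the local Hecke operator, $\psi_a$ is nilpotent on $i_a^*\IC$ and invertible on $i_a^!\IC$.

\subsection{}\label{ss:cube}
Let $I=\{a_1<\dots<a_m\}$ be a subset of $\{1,\dots,r\}$. Put $P_I=\bigcap_{a\in I}P_a$, with $P_\varnothing=G$, and
\[
\partial_I=(i_{a_m*}i_{a_m}^*)\dotsm(i_{a_1*}i_{a_1}^*).
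\]
Define $\partial^0_I$ in the same way from the $\sS_a^0$.

By a \emph{system} $A$ we mean a $G(\bQ_q)$-equivariant family of constructible $\bQ_\ell$-complexes $A_{K'}$ on the tower $(\ov\Sh_{K^qK',E_v})_{K'\subseteq K_q}$, such that $A_{K'}$ is the $K'/K''$-invariant part of the direct image of $A_{K''}$ whenever $K''$ is normal in $K'$. Examples are $\IC$, $j_*\bQ_\ell$ and $i_{a*}i_a^!\IC$. Put
\[
\sM_I(A)=\varinjlim_{K'\supseteq K_q\cap P_I}R\Ga(\ov\Sh_{K^qK',\ov\bQ_p},\partial_I^0A_{K'})\in D(\Ga_{E_v},\bQ_\ell),
\]
where $K'$ runs over open subgroups of $K_q$.

For $a\in I$ we have $z_a\in P_I(\bQ_q)$ and $z_a(K_q\cap P_I)z_a^{-1}\subseteq K_q\cap P_I$. So translation by $z_a^{-1}$ is an endomorphism of this pro-system of varieties, and it preserves the subsets used in $\partial_I^0$. These translations make $\sM_I(A)$ a module over the polynomial ring $\bQ_\ell[t_a:a\in I]$. For $I\subseteq I'$, the units of adjunction give maps $\sM_I(A)\to\sM_{I'}(A)$ linear over this ring. In other words, $I\mapsto\sM_I(A)$ is a module over the cube of polynomial rings.
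\begin{lem*}
The natural map $R\Ga(\ov\Sh_{K,\ov\bQ_p},\partial_IA_{K_q})\to\sM_I(A)$ is an isomorphism. For $a=\min I$, it identifies $t_a$ with the endomorphism induced by the local Hecke operator on $i_a^*A_{K_q}$.
\end{lem*}
\begin{proof}
Fix $k$, and let $\mathcal H$ be the colimit of $H^k(\ov\Sh_{K^qK',\ov\bQ_p},\partial_IA_{K'})$ over all open $K'\subseteq K_q$. This is a smooth representation of $G(\bQ_q)$, and the terms of the colimit are its spaces of invariants. At level $K'$, the stratum $\sS_a$ decomposes into open and closed pieces indexed by $P_a(\bQ_q)\backslash G(\bQ_q)/K'$. These decompositions make $\mathcal H$ the space of sections of an equivariant sheaf on $\prod_{a\in I}P_a(\bQ_q)\backslash G(\bQ_q)$.

A tuple of pieces contributes only if it comes from a chain of rational boundary components, each in the closure of the previous one. The parabolics of such a chain are simultaneously $G(\bQ)$-conjugate to standard ones. So the sheaf is supported on the closed orbit $P_I(\bQ_q)\backslash G(\bQ_q)$, and $\mathcal H$ is induced from the stalk $\mathcal H_0$ at the base point. By definition, $H^k(\sM_I(A))=\mathcal H_0^{K_q\cap P_I}$. This equals $\mathcal H^{K_q}$, since $G(\bQ_q)=P_I(\bQ_q)K_q$.

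For the second assertion, the two maps defining the local Hecke operator agree on the closure of $\sS_a^0$. When $a=\min I$, all later operations in $\partial_I^0$ take place on this closure.
\end{proof}

\subsection{}\label{ss:W}
Let $\sW(A)$ be the total fiber of the localized cube
\[
I\mapsto\sM_I(A)\big[\psi_a(t_a)^{-1}:a\in I\big].
\]
This is exact in $A$, and it maps to the initial vertex $R\Ga(\ov\Sh_{K,\ov\bQ_p},A_{K_q})$.
\begin{prop*}
The maps
\[
\IH(\ov\Sh_{K,\ov\bQ_p},\bQ_\ell)\longleftarrow\sW(\IC)\longrightarrow\sW(j_*\bQ_\ell)
\]
are isomorphisms in $D(\Ga_{E_v},\bQ_\ell)$.
\end{prop*}
\begin{proof}
Let $I$ be nonempty, with $a=\min I$. By \ref{ss:looijenga} and Lemma \ref{ss:cube}, $\psi_a(t_a)$ is nilpotent on $\sM_I(\IC)$. So every vertex of the localized cube for $\IC$ vanishes, except the initial one. This proves that the left map is an isomorphism.

The fiber of $\IC\to j_*\bQ_\ell$ is an iterated extension of the systems $A=i_{a*}i_a^!\IC$ with $a\geq1$. We show that $\sW(A)=0$ for each of them. Let $a\notin I$. If $I$ has an element smaller than $a$, then $\partial_IA=\partial_{I\cup\{a\}}A=0$, because $A$ is supported on the closure of $\sS_a$. Otherwise $\partial_IA\to\partial_{I\cup\{a\}}A$ is an isomorphism, and $a$ is the least element of $I\cup\{a\}$. By \ref{ss:looijenga} and Lemma \ref{ss:cube}, $\psi_a(t_a)$ is then already invertible on $\sM_{I\cup\{a\}}(A)$. In both cases, the edge $I\subseteq I\cup\{a\}$ of the localized cube is an isomorphism. So the total fiber vanishes.
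\end{proof}

\subsection{}
\begin{proof}[Proof of Theorem A]
First let $K$ be as in \ref{ss:looijenga}. Put
\[
\sM_I^{\mathrm{plec}}=\varinjlim_{K'\supseteq K_q\cap P_I}\Phi_{K^qK'}(\partial_I^0,\bQ_\ell)\in D(\Ga,\bQ_\ell).
\]
By \ref{ss:Y}, the translations by $z_a^{-1}$ for $a\in I$ act on the pro-system of the $\cY_{K^qK'}$ over $\fB$. They preserve the substacks used in $\partial_I^0$ and the complexes $\cA(\La)$. So $I\mapsto\sM_I^{\mathrm{plec}}$ is again a module over the cube of polynomial rings. By Corollary \ref{ss:lift} and the functoriality of \eqref{eq:zigzag}, its restriction to $\Ga_{E_v}$ is the module $I\mapsto\sM_I(j_*\bQ_\ell)$.

Localize as in \ref{ss:W}, and let $\sW^{\mathrm{plec}}_K$ be the total fiber. Restriction to $\Ga_{E_v}$ commutes with both operations. By Proposition \ref{ss:W}, $\sW_K^{\mathrm{plec}}$ lifts $\IH(\ov\Sh_{K,\ov\bQ_p},\bQ_\ell)$. In particular it lies in $D^b(\Ga,\bQ_\ell)$.

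Next we check that the lift is canonical. The construction works with any finite nonempty set of pairs $(q,e)$: one uses the product of the groups $G(\bQ_q)$, and inverts all the corresponding polynomials. Enlarging the set gives a map between the lifts. This map is compatible with the identifications in Proposition \ref{ss:W}, so it is an isomorphism. Thus the lift does not depend on $q$ or $e$. Two choices of torus and minimal parabolic are conjugate under an element of $G(\bQ)$. That element lies in $K_q$ for almost all $q$, and translation by it identifies the two constructions.

Let $g\in G(\bA_f)$, and let $K_1$ and $K_2$ be two such levels with $g^{-1}K_1g\subseteq K_2$. Choose $q$ good for both, with $g_q\in K_{1,q}=K_{2,q}$. Then translation by the prime-to-$q$ part of $g$ gives a map $\sW^{\mathrm{plec}}_{K_2}\to\sW^{\mathrm{plec}}_{K_1}$ lifting the usual pullback. This is the compatibility with $G(\bA_f)$.

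Finally, an arbitrary $K$ has an open normal subgroup $K_1$ of the form treated above. The finite group $K/K_1$ acts on the whole construction at level $K_1$. The invariants in $\sW_{K_1}^{\mathrm{plec}}$ give the lift at level $K$, and they do not depend on $K_1$.
\end{proof}

\end{document}
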